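# Return to Equilibrium of an Interacting Condensate through a Point Contact

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an infinitely extended gas of interacting hard-core Bosons on $\mathbb Z^d$ which exchanges particles with an ideal Bose gas at a single lattice site. We prove that the whole system has the property of Return to Equilibrium. The result holds in every dimension, at every positive temperature, for every equilibrium state, for every nonzero strength of the contact, and for all bounded finite-range density interactions and external potentials. It includes the condensed phase in three dimensions, where the asymptotic state remembers the initial condition only through the weights of the pure phases. It also includes disordered systems which, without the contact, have localized conserved quantities.

We derive the result from the spectrum of the Liouville operator: the kernel is generated by the center of the observable algebra, and the remaining spectrum is absolutely continuous. Our main tool is a non-perturbative bound on the singular subspace of an arbitrary quantum system coupled to a thermal Bose field through a two-level subsystem.

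## 1 Introduction

This paper concerns the long time behaviour of an infinitely extended, interacting quantum gas after a local disturbance of its thermal equilibrium. The gas may contain a Bose–Einstein condensate. It touches a heat reservoir, an ideal Bose gas, at one point only.

Return to Equilibrium means that the disturbance disappears. In the models for which this has been established, the infinitely extended part of the system is free, or equivalent to a free system, and the interaction is localized. This is also the case in Merkli's study of a condensate coupled to a quantum dot [M2], which is our starting point. Here the condensed gas interacts with itself everywhere, with arbitrary strength, and the dot is one of its sites.

The proof has two steps. First we show that whatever fails to relax is made of observables which commute with the contact site at all times. This step needs no information about the spectrum of the gas. Then we show that, for the lattice gas, such observables belong to the center, so that they only label the pure phases.

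### 1.1 Return to Equilibrium in the presence of several phases

Let $\omega$ be an equilibrium (KMS) state for a dynamics $\sigma^t$. If a symmetry is spontaneously broken, $\omega$ can be a superposition $\int\omega^\xi\,d\mu(\xi)$ of pure phases. A local operation $B$ can change their weights, and the dynamics cannot restore them. Following [M2], the appropriate form of Return to Equilibrium is then

$$\lim_{t\to\infty}\omega\big(B^*\sigma^t(A)B\big)=\int\omega^\xi(B^*B)\,\omega^\xi(A)\,d\mu(\xi).\tag{1.1}$$

For a single phase this is the usual mixing property. It was derived from asymptotic abelianness in [R], and obtained for the XY chain in [Ar] and for locally perturbed ideal Fermi gases in [BM]. For a small system weakly coupled to a free Bose field, see [JP, BFS, M1, DJ, FM, DK] and the review [DJP2]. Strong coupling is treated in [KMS] when the tunnelling is small, and the Liouvillian at arbitrary coupling is studied in [Mø]. For an ideal condensate coupled to a dot, [M2] proves (1.1) in the ergodic mean, up to an error which vanishes with the coupling constant.

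Less is known about extended systems with interactions. Narnhofer [N] argues for decay of time correlations in Galilei invariant Fermi systems, in the tracial state or under clustering assumptions. Ampelogiannis and Doyon [AD] prove ergodicity of translation invariant lattice models along almost every space-time ray, which does not decide the case of velocity zero. We know of no earlier proof of (1.1) for an interacting condensate.

### 1.2 A lattice Bose gas with a point contact

The gas has the formal Hamiltonian

$$H=-\sum_{x\sim y}c_x^*c_y+\sum_{X}v(X)\prod_{x\in X}n_x .\tag{1.2}$$

Here $c_x^*$ creates a hard-core Boson at $x\in\mathbb Z^d$, $n_x=c_x^*c_x$, and the first sum runs over ordered pairs of nearest neighbours. The function $v$ contains the chemical potential, external potentials and interactions. For $v=0$, $d\geq3$ and low temperature, the gas has a condensate [DLS]. In spin language, (1.2) also covers the spin-$\frac12$ XXZ and Heisenberg models in any bounded longitudinal field, which may be random.

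The origin exchanges particles with the reservoir through the interaction used in [M2],

$$\lambda\big(c_0^*\otimes a(g)+c_0\otimes a^*(g)\big).\tag{1.3}$$

We prove (1.1) for all $\lambda\ne0$ and for all observables, including those far away from the origin.

A perturbative approach faces two obstacles. The spectrum of the isolated gas is unknown and may contain dense eigenvalues. Moreover, a mode far from the origin may couple arbitrarily weakly to the contact, so there is no uniform Fermi Golden Rule bound. We work with exact commutation relations instead. Vectors in the singular subspace of the Liouvillian are vacua for both the incoming and the outgoing field. They therefore come from observables which commute with both fields. Scattering a short, strong pulse off the origin shows that these observables commute with $c_0$. This property then spreads over the lattice.

Asymptotic fields and their vacua are classical tools of scattering theory at zero temperature [HK, DG]. Commutant criteria for relaxation are familiar for Markovian dynamics [Fr]. Spreading control through a spin network by commutators is an idea from quantum control theory [BBBG], and the use of a branch point in Section 5.3 is modelled on [BC]. On $\mathbb Z^d$ there is an additional difficulty: lattice symmetries can prevent the origin from generating all observables. We overcome it by using sites which tend to infinity.

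## 2 Definition of the model and main results

### 2.1 Definition of model

#### 2.1.1 The uncoupled system

Let $d\ge1$. Each site carries the algebra of $2\times2$ matrices, generated by $c_x$ with $c_x^2=0$ and $c_xc_x^*+c_x^*c_x=1$. Operators at different sites commute. We set $s_x=2n_x-1=[c_x^*,c_x]$. Let $\mathfrak A_{\rm loc}$ be the algebra of local observables and $\mathfrak A$ its norm closure.

In (1.2), $v$ is any bounded real function on the finite subsets of $\mathbb Z^d$ which vanishes on sets of sufficiently large diameter. No translation invariance is assumed. Then $H$ defines a dynamics $\tau^t$ of $\mathfrak A$, with $\frac{d}{dt}\tau^t(A)=i\tau^t([H,A])$ for local $A$ [BR, Section 6.2].

Fix $0<\beta<\infty$ and **any** $(\tau,\beta)$-KMS state $\omega_S$. We let $\mathfrak A$ act on its GNS space $\mathcal H_S$, with cyclic vector $\Omega_S$, and put $\mathcal M_S=\mathfrak A''$. The vector $\Omega_S$ is separating for $\mathcal M_S$. Let $J_S$ be the modular conjugation, and let $L_S$ be the Liouvillian, which implements $\tau^t$ and annihilates $\Omega_S$.

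The reservoir has one-particle space $\mathfrak h=L^2(\mathbb R^3,d^3k)$ and dispersion relation $\nu(k)=|k|$ or $\nu(k)=|k|^2$. Put $\rho=(e^{\beta\nu}-1)^{-1}$. On the Bosonic Fock space $\mathcal F$ over $\mathfrak h\oplus\mathfrak h$ we denote the vacuum by $\Omega_R$, the number operator by $N$ and the annihilation operators by $b(h)$. We set

$$\Phi(h)=2^{-1/2}\big(b(h)+b^*(h)\big),\qquad \mathbf W(h)=e^{i\Phi(h)}.$$

For $f\in\mathfrak h$ with $\sqrt\rho f\in\mathfrak h$, the Araki–Woods representation [AW] is given by

$$W(f)=\mathbf W\big(\sqrt{1+\rho}\,f\oplus\sqrt\rho\,\bar f\,\big),\qquad a(f)=b\big(\sqrt{1+\rho}\,f\oplus0\big)+b^*\big(0\oplus\sqrt\rho\,\bar f\,\big).$$

The $W(f)$ generate a factor $\mathcal R$. Its Liouvillian is $L_R=d\Gamma(\nu\oplus(-\nu))$, and its modular conjugation satisfies

$$J_R\mathbf W(f_1\oplus\bar f_2)J_R=\mathbf W(-f_2\oplus-\bar f_1).\tag{2.1}$$

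For the combined system we set

$$\mathcal H=\mathcal H_S\otimes\mathcal F,\quad \mathcal M=\mathcal M_S\,\bar\otimes\,\mathcal R,\quad \Omega_0=\Omega_S\otimes\Omega_R,\quad J=J_S\otimes J_R,\quad L_0=L_S+L_R .$$

Trivial tensor factors are omitted. Since $\mathcal R$ is a factor, $\mathcal M$ and $\mathcal M_S$ have the same center $\mathcal Z$.

#### 2.1.2 The coupled system

Let $g,\nu^{-1/2}g\in\mathfrak h$, $\lambda\in\mathbb R$ and $\zeta\in\mathbb C$. With $c=c_0$, define

$$V=\lambda\big(c^*\otimes(a(g)+\zeta)+c\otimes(a^*(g)+\bar\zeta)\big),\qquad I=V-JVJ.\tag{2.2}$$

The constant $\zeta$ allows the reservoir to have a condensate as well. In a pure phase of the condensed ideal gas, $a(g)$ is shifted by such a constant [M2].

Both $V$ and $I$ change $N$ by at most one and are bounded relative to $(N+1)^{1/2}$. Finite particle vectors are therefore entire analytic for $V$. In particular, $V$ is essentially selfadjoint on them and $\Omega_0\in D(e^{-\beta V/2})$. Apart from a bounded element of $\mathcal M$, $V$ is a sum of two products of a selfadjoint element of $\mathcal M_S$ with a field operator. By the Trotter formula it is affiliated with $\mathcal M$.

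The operators $L_0+V$ and $L_0+I$ are essentially selfadjoint on the finite particle vectors in $D(L_0)$. Indeed, let $\psi$ be an eigenvector of the adjoint with eigenvalue $\pm i$. Its $n$-particle components $\psi_n$ lie in $D(L_0)$. Pair the eigenvalue equation with $\psi_0+\dots+\psi_k$ and take imaginary parts to get

$$\sum_{n\le k}\|\psi_n\|^2\le C\sqrt{k+1}\,\|\psi_k\|\,\|\psi_{k+1}\|.$$

Dividing by $\sqrt{k+1}$ and summing over $k$ forces $\psi=0$.

These are the hypotheses of the perturbation theory of KMS states in [DJP1, Sections 3 and 5]. Denote the closure of $L_0+I$ by $L$. That theory gives the following facts.

- The formula $\sigma^t(A)=e^{itL}Ae^{-itL}=e^{it(L_0+V)}Ae^{-it(L_0+V)}$ defines a $W^*$-dynamics of $\mathcal M$, and $J$ commutes with $e^{itL}$.
- The vector $e^{-\beta(L_0+V)/2}\Omega_0$ exists. Its normalization $\Omega$ is cyclic and separating for $\mathcal M$, and defines a $(\sigma,\beta)$-KMS state $\omega$.
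- The modular conjugation of $\Omega$ is $J$, its modular operator is $e^{-\beta L}$, and $L\Omega=0$.

Let $\omega=\int\omega^\xi d\mu(\xi)$ be the central decomposition. Let $E:\mathcal M\to\mathcal Z\cong L^\infty(d\mu)$ be the $\omega$-preserving conditional expectation, so that $E(A)(\xi)=\omega^\xi(A)$. The vector $E(A)\Omega$ is the orthogonal projection of $A\Omega$ onto $\overline{\mathcal Z\Omega}$.

### 2.2 Main results

For $f,f'\in\mathfrak h$ and $r>0$, let $\langle f,f'\rangle_r$ be the integral of $\bar ff'$ over the sphere $\nu(k)=r$, normalized so that $\langle f,f'\rangle=\int_0^\infty\langle f,f'\rangle_r\,dr$. We assume the following about the form factor.

**(A1)** *Integrability.* The functions $g$ and $\nu^{-1/2}g$ belong to $\mathfrak h$.

**(A2)** *Coupling at high frequencies.* The function $\gamma(r)=\langle g,g\rangle_r$ is continuous on $(0,\infty)$, and $\gamma(r)>0$ for all sufficiently large $r$.

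*Remark.* Condition (A1) was used to construct $\Omega$. It allows $g(0)\neq0$ for both dispersion relations. Condition (A2) does not refer to the energy levels of the gas, and $\gamma$ may decay arbitrarily fast. A Gaussian satisfies both conditions.

**Theorem 2.1 (Return to Equilibrium).** *Assume (A1), (A2) and $\lambda\ne0$. For every normal state $\eta$ of $\mathcal M$ and every $A\in\mathcal M$,*

$$\lim_{t\to\pm\infty}\eta\big(\sigma^t(A)\big)=\eta\big(E(A)\big).\tag{2.3}$$

*In particular, (1.1) holds for all $A,B\in\mathcal M$. If $\omega_S$ is an extremal KMS state, the limit in (2.3) is $\omega(A)$.*

The normal states include the uncoupled equilibrium state and all local perturbations of it and of $\omega$. Theorem 2.1 follows from the next result.

**Theorem 2.2 (Spectrum of the Liouvillian).** *Assume (A1), (A2) and $\lambda\neq0$. Then $\ker L=\overline{\mathcal Z\Omega}$, and the spectrum of $L$ on $(\ker L)^\perp$ is purely absolutely continuous.*

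#### 2.2.1 The role of the contact

The condition $\lambda\ne0$ cannot be dropped. Take $d=1$ and let $v$ be an external potential. The Jordan–Wigner transformation maps the gas to free Fermions, and the occupation number of any bound state is a conserved, non-central observable. For a random potential there is a complete family of these. By Theorem 2.2, an arbitrarily weak contact at one site destroys all of them. The same is true of any quasi-local integrals of motion that an interacting disordered gas may have.

We obtain no rate of convergence. We also do not decide whether the isolated, translation invariant gas in three dimensions returns to equilibrium.

#### 2.2.2 Proof of Theorem 2.1

By Theorem 2.2 and the Riemann–Lebesgue lemma, $\sigma^t(A)\Omega=e^{itL}A\Omega$ converges weakly to $E(A)\Omega$. For $m_1,m_2\in\mathcal M'$ we thus have

$$\langle m_1\Omega,\sigma^t(A)m_2\Omega\rangle=\langle m_2^*m_1\Omega,\sigma^t(A)\Omega\rangle\longrightarrow\langle m_1\Omega,E(A)m_2\Omega\rangle .$$

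The set $\mathcal M'\Omega$ is dense and $\sigma^t(A)$ is uniformly bounded. Hence $\sigma^t(A)\to E(A)$ $\sigma$-weakly, which is (2.3). Since $E(A)$ is central, $\omega(B^*E(A)B)$ equals the right side of (1.1). If $\omega_S$ is extremal, then $\mathcal Z=\mathbb C1$. ∎

## 3 An abstract theorem on the singular spectrum, with an application

### 3.1 The abstract theorem

Let $(\mathcal M_S,\tau^t)$ now be an arbitrary $W^*$-dynamical system with a cyclic and separating $\beta$-KMS vector $\Omega_S$. Let $c\in\mathcal M_S$ satisfy $c^2=0$ and $cc^*+c^*c=1$. The construction of Section 2.1.2 applies without change. Define the *dark algebra*

$$\mathcal D=\big\{y\in\mathcal M_S:\ [y,\tau^t(c)]=[y,\tau^t(c^*)]=0\ \text{ for all }t\big\}.$$

It is a $\tau$-invariant von Neumann algebra, and it depends only on the isolated system. Let $\mathcal H_{\rm sing}$ be the sum of the pure point and singular continuous subspaces of $L$.

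**Theorem 3.1 (Singular vectors are dark).** *Assume (A1), (A2) and $\lambda\ne0$. Then $\mathcal H_{\rm sing}\subset\overline{\mathcal D\Omega}$.*

We prove this in Section 4.

### 3.2 The application

**Theorem 3.2 (The lattice gas has no dark observables).** *For the Hamiltonian (1.2), any KMS state $\omega_S$ and $c=c_0$, we have $\mathcal D=\mathcal Z$.*

We prove this in Section 5. The center is fixed pointwise by the modular group, so Theorems 3.1 and 3.2 give

$$\overline{\mathcal Z\Omega}\subset\ker L\subset\mathcal H_{\rm sing}\subset\overline{\mathcal Z\Omega}.$$

This proves Theorem 2.2.

Both proofs use a standard consequence of the KMS condition. Let $\varphi_\epsilon$ be the centered Gaussian density of variance $\epsilon^2$. For $Y\in\mathcal M$ set

$$Y_\epsilon=\int\varphi_\epsilon(t)\,\sigma^t(Y)\,dt\in\mathcal M,\qquad Y'_\epsilon=\int\varphi_\epsilon(t+i\beta/2)\,J\sigma^t(Y^*)J\,dt\in\mathcal M'.\tag{3.1}$$

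The identity $Y_\epsilon\Omega=Je^{-\beta L/2}Y_\epsilon^*\Omega$ yields

$$Y_\epsilon\Omega=Y'_\epsilon\Omega,\qquad\|Y'_\epsilon\|\le e^{\beta^2/(8\epsilon^2)}\|Y\|.\tag{3.2}$$

The same statements hold for $(\mathcal M_S,\tau^t,\Omega_S)$.

## 4 Proof of Theorem 3.1

### 4.1 Asymptotic Weyl operators

Let $\mathcal E$ be the set of $f\in\mathfrak h$ such that

- $\langle f,f\rangle_r$ is bounded and vanishes outside a compact subset of $(0,\infty)$, and
- $\langle g,f\rangle_r$ is a smooth function of $r$.

This is a complex vector space, invariant under multiplication by smooth functions of $\nu$. It contains every $f$ which satisfies the first condition and has $\langle g,f\rangle_r\equiv0$. It also contains

$$f=\theta(\nu)\gamma(\nu)^{-1}g,\qquad\theta\in C_0^\infty(\{\gamma>0\}),\qquad\text{for which }\ \langle g,f\rangle_r=\theta(r).\tag{4.1}$$

These two families span a dense set for the norm $\|\sqrt{1+\rho}f\|$. Hence the $W(f)$ with $f\in\mathcal E$ generate $\mathcal R$.

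Let $\mathcal E_2=\{f_1\oplus\bar f_2:f_1,f_2\in\mathcal E\}$. We write $f_t=e^{it\nu}f$ and $h_t=e^{it(\nu\oplus(-\nu))}h$. A Weyl operator shifts $b(k)$ by a constant, $\mathbf W(h)^*b(k)\mathbf W(h)=b(k)+\frac i{\sqrt2}\langle k,h\rangle$. On $D(N^{1/2})$ we therefore have

$$[I,\mathbf W(h)]=\mathbf W(h)K(h),$$

where $K(h)$ is a linear combination of $c,c^*,JcJ,Jc^*J$ and is real linear in $h$. For $h\in\mathcal E_2$, the coefficients of $K(h_t)$ are Fourier transforms of functions in $C_0^\infty$. So $\|K(h_t)\|$ decays faster than any power of $t$.

Put $\Gamma(t)=e^{itL}e^{-itL_0}$ and

$$\mathbf W_t(h)=\Gamma(t)\mathbf W(h)\Gamma(t)^*=e^{itL}\mathbf W(h_{-t})e^{-itL}.$$

For a finite particle vector $\psi$, the Dyson series for $\Gamma(t)^*\psi$ converges in the graph norm of $N$, because its $n$-th term is $O(C^n|t|^n/\sqrt{n!})$. Its sum is identified with $\Gamma(t)^*\psi$ by testing the Schrödinger equation on the core from Section 2.1.2. We may thus differentiate matrix elements between such vectors, and obtain

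$$\frac d{dt}\mathbf W_t(h)=i\,\mathbf W_t(h)\,e^{itL}K(h_{-t})e^{-itL}.\tag{4.2}$$

The right side is bounded and strongly continuous, so (4.2) holds strongly on $\mathcal H$.

For $h\in\mathcal E_2$ it follows that the norm limits $\mathbf W_\pm(h)=\lim_{t\to\pm\infty}\mathbf W_t(h)$ exist. They obey the Weyl relations, and

$$e^{itL}\mathbf W_\pm(h)e^{-itL}=\mathbf W_\pm(h_t),\qquad\|\mathbf W_\pm(h)-\mathbf W(h)\|\le\kappa_\pm(h):=\int_0^\infty\|K(h_{\mp u})\|\,du.\tag{4.3}$$

For $f\in\mathcal E$, a special case is

$$W_\pm(f)=\lim_{t\to\pm\infty}\sigma^t(W(f_{-t}))\in\mathcal M .$$

By (2.1), and since $J$ commutes with $e^{itL}$ and $e^{itL_0}$, the operator $JW_\pm(f)J$ is also of the form $\mathbf W_\pm(h)$ with $h\in\mathcal E_2$.

As $W(f)$ commutes with $JVJ$, equation (4.2) gives $W_\pm(f)=W(f)U_f(\pm\infty)$. Here $U_f(0)=1$ and

$$\frac d{dt}U_f(t)=iU_f(t)\,\sigma^t\big(\chi(t)c^*+\overline{\chi(t)}c\big),\qquad\chi(t)=\frac{i\lambda}{\sqrt2}\int e^{-itr}\langle g,f\rangle_r\,dr.\tag{4.4}$$

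We introduce the $\sigma$-invariant von Neumann algebra

$$\mathcal A=\big\{y\in\mathcal M:\ [y,W_+(f)]=[y,W_-(f)]=0\ \text{ for all }f\in\mathcal E\big\}.$$

We shall prove that $\mathcal H_{\rm sing}\subset\overline{\mathcal A\Omega}$ and that $\mathcal A\subset\mathcal D$.

### 4.2 Singular vectors are asymptotic vacua

**Lemma 4.1.** *For $\psi\in\mathcal H_{\rm sing}$ and $h\in\mathcal E_2$,*

$$\langle\psi,\mathbf W_\pm(h)\psi\rangle=e^{-\|h\|^2/4}\|\psi\|^2 .$$

*Proof.* By (4.3), $\|\mathbf W_\pm(sh)-\mathbf W(sh)\|\le|s|\kappa_\pm(h)$ for real $s$. Hence $s\mapsto\mathbf W_\pm(sh)$ is strongly continuous. Its generator $\Phi_\pm(h)$ has the same domain as $\Phi(h)$, and differs from it by an operator of norm at most $\kappa_\pm(h)$.

The annihilation operators $b_\pm(h)=2^{-1/2}(\Phi_\pm(h)+i\Phi_\pm(ih))$ therefore have the same domain as $b(h)$, and

$$\|b_\pm(h)-b(h)\|\le\kappa_\pm(h)+\kappa_\pm(ih).\tag{4.5}$$

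In particular, $D(N^{1/2})$ is a core for the adjoint $b_\pm^*(h)$. On any finite dimensional subspace of $\mathcal E_2$, the representation $\mathbf W_\pm$ is a multiple of the Fock representation, by the Stone–von Neumann theorem. So the canonical commutation relations hold for $b_\pm$ as identities between forms.

Let $\phi\in D(N^{1/2})$ and $\vartheta=b^*_\pm(h)\phi$. By (4.3) we have $e^{itL}\vartheta=b_\pm^*(h_t)e^{itL}\phi$. The commutation relations give

$$\langle\vartheta,e^{itL}\vartheta\rangle=\langle h,h_t\rangle\langle\phi,e^{itL}\phi\rangle+\big\langle b_\pm(h_t)\phi,\,e^{itL}b_\pm(h_{-t})\phi\big\rangle.\tag{4.6}$$

We claim that this function of $t$ is square integrable. Plancherel's theorem and the definition of $\mathcal E$ give $\int|\langle h_t,k\rangle|^2dt\le C\|k\|^2$ for all $k\in\mathfrak h\oplus\mathfrak h$. This takes care of the first term. By second quantization it also gives

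$$\int\|b(h_t)\phi\|^2dt\le C\|N^{1/2}\phi\|^2 .$$

Next, $\kappa_\pm(h_t)$ and $\kappa_\pm(ih_t)$ are bounded in $t$ and decay rapidly as $t\to\mp\infty$. By (4.5), $\|b_\pm(h_t)\phi\|$ is bounded on $\mathbb R$ and square integrable on one half-line. Hence $\|b_\pm(h_t)\phi\|\,\|b_\pm(h_{-t})\phi\|$ is square integrable on both half-lines, and the claim follows.

The spectral measure of $\vartheta$ is thus absolutely continuous. So $\psi\in\mathcal H_{\rm sing}$ is orthogonal to $b^*_\pm(h)D(N^{1/2})$. Since $D(N^{1/2})$ is a core, $\psi\in D(b_\pm(h))$ and $b_\pm(h)\psi=0$. Thus $\psi$ is a vacuum for the mode $h$, and the assertion follows. ∎

### 4.3 From vectors to observables

**Lemma 4.2.** $\mathcal H_{\rm sing}\subset\overline{\mathcal A\Omega}$.

*Proof.* Let $Y=W_\pm(f)$ with $f\in\mathcal E$. By (3.1), the operator $Y_\epsilon-Y'_\epsilon$ is an absolutely convergent integral of operators $\mathbf W_\pm(h)$, all with the same sign. The Weyl relations and Lemma 4.1 show that $\|(Y_\epsilon-Y'_\epsilon)\psi\|$ has the same value for all unit vectors $\psi\in\mathcal H_{\rm sing}$. For $\psi=\Omega$ this value is zero, by (3.2). Therefore

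$$Y_\epsilon\psi=Y'_\epsilon\psi\qquad\text{for all }\psi\in\mathcal H_{\rm sing}.\tag{4.7}$$

By density, it suffices to consider $\psi\in\mathcal H_{\rm sing}$ with bounded spectral support for $L$. As in [BR, Proposition 2.5.9], define an operator on $\mathcal M'\Omega$ by

$$y\,m\Omega=m\psi,\qquad m\in\mathcal M'.$$

It is closable, because its adjoint contains the densely defined map $m\Omega\mapsto mJe^{-\beta L/2}\psi$.

The graph of $y$ is invariant under $m\oplus m$ for $m\in\mathcal M'$. It is also invariant under $Y_\epsilon\oplus Y_\epsilon$, since (3.2) and (4.7) give

$$(Y_\epsilon m\Omega,\,Y_\epsilon m\psi)=(mY'_\epsilon\Omega,\,mY'_\epsilon\psi).$$

The set consisting of $\mathcal M'$ and all the $Y_\epsilon$ is closed under adjoints. Its commutant is $\mathcal A$, because $Y_\epsilon\to Y$ strongly as $\epsilon\to0$ and $\mathcal A$ is $\sigma$-invariant. Hence the closure $\bar y$ is affiliated with $\mathcal A$. The operators $y_n=\bar y\,1(|\bar y|\le n)$ belong to $\mathcal A$, and $y_n\Omega\to\psi$. ∎

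### 4.4 Short pulses

**Lemma 4.3.** *Every element of $\mathcal A$ commutes with $c$ and $c^*$.*

*Proof.* For $f\in\mathcal E$, the commutant $\mathcal A'$ contains $W_-(f)^*W_+(f)=U_f(-\infty)^*U_f(\infty)$. By (4.4) this operator equals

$$\sum_{n\ge0}i^n\int_{t_1<\dots<t_n}\ \prod_{j=1}^n\sigma^{t_j}\big(\chi(t_j)c^*+\overline{\chi(t_j)}c\big)\,dt_1\cdots dt_n,\tag{4.8}$$

with the factors ordered from left to right.

Choose $\theta\in C_0^\infty(\mathbb R)$ which is positive on $(1,3)$ and zero elsewhere, and put $P(t)=\int e^{-itr}\theta(r)\,dr$. Let $z\in\mathbb C$. For small $\epsilon>0$ we have $\gamma>0$ on $[1/\epsilon,3/\epsilon]$, by (A2). Since $\lambda\neq0$, (4.1) provides an $f\in\mathcal E$ with

$$\frac{i\lambda}{\sqrt2}\langle g,f\rangle_r=-iz\,\epsilon r\,\theta(\epsilon r),\qquad\text{that is,}\qquad\chi(t)=z\epsilon^{-1}P'(t/\epsilon).$$

Rescale the times in (4.8) by $\epsilon$, and let $\epsilon\to0$. We have $\sigma^{\epsilon t}(c)\to c$ and $\sigma^{\epsilon t}(c^*)\to c^*$ strongly. By dominated convergence, (4.8) tends strongly to

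$$S(z)=\sum_{n\ge0}i^n\int_{t_1<\dots<t_n}\ \prod_{j=1}^n\big(zP'(t_j)c^*+\overline{zP'(t_j)}\,c\big)\,dt_1\cdots dt_n .$$

So $S(z)\in\mathcal A'$ for all $z$. This is a norm convergent power series in $z$ and $\bar z$, and all its coefficients lie in $\mathcal A'$.

Since $(c^*)^2=0$ and $c^*cc^*=c^*$, the coefficient of $z^2\bar z$ is $i^3c^*$ times

$$\int_{t_1<t_2<t_3}P'(t_1)\overline{P'(t_2)}P'(t_3)\,dt_1dt_2dt_3=-\int P^2\,\overline{P'}\,dt=-2\pi i\int r\,\theta(r)\,(\theta*\theta)(r)\,dr .$$

The last integrand is non-negative, and positive on $(2,3)$. Hence $c^*\in\mathcal A'$, and so $c\in\mathcal A'$. ∎

### 4.5 End of the proof

Since $\mathcal A$ is $\sigma$-invariant, Lemma 4.3 shows that it commutes with $\sigma^t(c)$ and $\sigma^t(c^*)$ for all $t$. It then commutes with $U_f(\infty)$, and so with $W(f)=W_+(f)U_f(\infty)^*$, for all $f\in\mathcal E$. These operators generate the factor $\mathcal R$. Hence

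$$\mathcal A\subset\mathcal M\cap\mathcal R'=\mathcal M_S .$$

As $\mathcal A$ commutes with $c$, $c^*$ and $\mathcal R$, it commutes with $e^{isV}$. The operator $(L_0+V)-V$ is essentially selfadjoint on the finite particle vectors in $D(L_0)$. The Trotter formula therefore gives

$$e^{itL_0}=\operatorname*{s-lim}_{n\to\infty}\big(e^{it(L_0+V)/n}e^{-itV/n}\big)^n .$$

Conjugation by each factor in parentheses maps $\mathcal A$ into itself and acts there as $\sigma^{t/n}$. It follows that $\tau^t(y)=\sigma^t(y)\in\mathcal A$ for $y\in\mathcal A$. Thus $\tau^{-t}(y)$ commutes with $c$ and $c^*$ for all $t$, which means that $y\in\mathcal D$. Together with Lemma 4.2, this proves Theorem 3.1. ∎

## 5 Proof of Theorem 3.2

Clearly $\mathcal Z\subset\mathcal D$. For the converse, let $\mathfrak B$ be the set of local observables which commute with $\mathcal D$. This is a unital $*$-algebra containing $c_0$. Since $\mathcal D$ is $\tau$-invariant, $A\in\mathfrak B$ implies $[H,A]\in\mathfrak B$. It suffices to prove that $c_x\in\mathfrak B$ for every $x$.

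### 5.1 Rules for producing elements of $\mathfrak B$

For a finite set $C\subset\mathbb Z^d$ and a set $F$ disjoint from it, put

$$n(C)=\sum_{x\in C}n_x,\qquad T(C,F)=\sum_{x\in C,\ z\in F,\ x\sim z}c_x^*c_z .$$

We call $C$ *counted* if $n(C)\in\mathfrak B$. Disjoint unions of counted sets are counted, and so is the complement of one counted set in a larger one.

**Lemma 5.1.** *Let $C$ and $F$ be disjoint counted sets.*

*(a) The operators $T(C,F)$ and $T(C,(C\cup F)^c)$ belong to $\mathfrak B$.*

*(b) Suppose that each $x\in C$ has exactly one neighbour $x'$ in $F$, and that these neighbours are distinct. Then $\{x':x\in C\}$ is counted.*

*Proof.* Let $T=T(C,C^c)$. The density terms of $H$ commute with $n(C)$, so $[H,n(C)]=T-T^*$. Also $[n(C),T-T^*]=T+T^*$. Hence $T\in\mathfrak B$, and (a) follows from $[T,n(F)]=T(C,F)$.

In case (b), $[T(C,F),T(C,F)^*]=\sum_{x\in C}(n_x-n_{x'})$. ∎

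We call a pair $(C,F)$ of disjoint finite sets *active* if $F$ is counted and

$$\sum_{x\in C}\varepsilon_xc_x^*\in\mathfrak B\tag{5.1}$$

for some operators $\varepsilon_x$ which are $\pm1$-valued functions of the occupation numbers in $F$. Let $\partial C$ be the set of sites outside $C$ which have an **odd** number of neighbours in $C$.

**Lemma 5.2.** *Let $(C,F)$ be active. Then:*

*(a) $C$ is counted.*

*(b) If $C'$ is counted, then $(C\cap C',F)$ and $(C\setminus C',F)$ are active.*

*(c) The pair $(\partial C\setminus F,\ C\cup F)$ is active.*

*Proof.* Denote the operator (5.1) by $Y$. Then $[Y,Y^*]=\sum_{x\in C}s_x$, which gives (a). Part (b) follows from $[n(C'),Y]=\sum_{x\in C\cap C'}\varepsilon_xc_x^*$.

For (c), Lemma 5.1 shows that $\mathfrak B$ contains

$$X=\big[Y,\,T(C,(C\cup F)^c)^*\big]=\sum_{z\notin C\cup F}m_zc_z^*,\qquad m_z=\sum_{x\in C,\ x\sim z}\varepsilon_xs_x .$$

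The $m_z$ are functions of the occupation numbers in $C\cup F$. They commute with each other and with all the $c_z,c_z^*$ in this sum. So $[X,X^*]=\sum_zm_z^2s_z$. Taking repeated commutators of this operator with $X$, we find that

$$\sum_zp(m_z)c_z^*\in\mathfrak B\qquad\text{for every odd polynomial }p.$$

The eigenvalues of $m_z$ are integers in $[-2d,2d]$, with the same parity as the number of neighbours of $z$ in $C$. Choose $p$ so that, on the integers in this interval, $p(m)=\operatorname{sign}m$ for odd $m$ and $p(m)=0$ for even $m$. This gives (c). ∎

These rules respect all lattice symmetries fixing the origin. The next rule does not, and it is the only one which uses the KMS condition.

Call a sequence $Y_n\in\mathfrak A_{\rm loc}$ *tame* if $\|Y_n\|+\|[H,Y_n]\|$ is bounded. Tame sequences form a $*$-algebra. Since $v$ is bounded and of finite range, any bounded sequence supported on a bounded number of sites is tame.

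**Lemma 5.3.** *Let $B_n\in\mathfrak B$ be tame, let $z_n\to\infty$ in $\mathbb Z^d$, and put $u_n=c_{z_n}+c_{z_n}^*$. Suppose that $A\in\mathfrak A_{\rm loc}$ equals a fixed noncommutative polynomial in $B_n,B_n^*,u_n,s_{z_n}$ for all large $n$. Then $A\in\mathfrak B$.*

*Proof.* For local $Y$ we have $\|\tau^t(Y)-Y\|\le|t|\,\|[H,Y]\|$. The Gaussian average $Y_\epsilon$, formed with $\tau^t$, thus satisfies $\|Y_\epsilon-Y\|\le\epsilon\|[H,Y]\|$. By (3.2), every tame sequence obeys

$$\|wY_n\Omega_S\|\le C\epsilon\|w\|+Ce^{\beta^2/(8\epsilon^2)}\|w\Omega_S\|\qquad(w\in\mathcal M_S),\tag{5.2}$$

with $C$ independent of $n$, $w$ and $\epsilon$.

Let $y\in\mathcal D$. It commutes with $B_n$ and $B_n^*$. By the Leibniz rule, $[y,A]$ is a fixed finite sum of terms $X_n[y,v_n]Y_n$, where $X_n,Y_n$ are tame and $v_n$ is $u_n$ or $s_{z_n}$.

Let $y_0$ be local, with $\|y_0\|\le\|y\|$. For large $n$ we have $[y,v_n]=[y-y_0,v_n]$. Applying (5.2) with $w=y-y_0$ to the tame sequences $Y_n$ and $v_nY_n$ gives

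$$\|[y,A]\Omega_S\|\le C\epsilon\|y\|+Ce^{\beta^2/(8\epsilon^2)}\|(y-y_0)\Omega_S\|,$$

with $C$ independent of $y_0$ and $\epsilon$. By the Kaplansky density theorem we can let $y_0\to y$ strongly. Then we let $\epsilon\to0$. Since $\Omega_S$ is separating, $[y,A]=0$. ∎

### 5.2 Propagation along the axes

Below, $e,e',e''$ range over mutually orthogonal unit vectors of $\mathbb Z^d$. Set

$$R_n=\{ne\}\ \ (n\geq1),\qquad F_n=\{0\}\cup R_1\cup\dots\cup R_n\ \ (n\ge0).$$

For $d\ge2$, set also

$$\Lambda_n=\{ne+e'\}\ \ (n\ge2),\qquad Q=\{3e+2e'\}.$$

**Lemma 5.4.** *The pairs $(R_n,F_{n-1})$, $n\geq1$, are active. If $d\geq2$, the pairs $(\Lambda_n,F_n)$, $n\geq2$, are active and $Q$ is counted.*

*Proof.* The pair $(\{0\},\emptyset)$ is active. By Lemma 5.2(c), so is $(R_1,F_0)$. For $d=1$ we have $\partial R_n\setminus F_{n-1}=R_{n+1}$, and the claim follows by induction.

Let $d\geq2$. Each site $e+e'$ has two neighbours in $R_1$, so $\partial R_1\setminus F_0=R_2$. For $n\geq2$ we have

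$$\partial R_n\setminus F_{n-1}=R_{n+1}\cup\Lambda_n .\tag{5.3}$$

Thus $(R_2,F_1)$ and $(R_3\cup\Lambda_2,F_2)$ are active. We must separate $R_3$ from $\Lambda_2$.

The neighbours of $R_3\cup\Lambda_2$ outside $F_2$ are of the forms

$$4e,\qquad3e+e',\qquad2e+2e',\qquad2e+e'+e'',\qquad e+e'.$$

A site of the first form has one neighbour in $R_3\cup\Lambda_2$, and each of the others has two. So $R_4$ is counted, by Lemma 5.2(c) and (a). Lemma 5.1(b), applied with $C=R_4$ and $F=R_3\cup\Lambda_2$, shows that $R_3$ is counted. By Lemma 5.2(b), both $(R_3,F_2)$ and $(\Lambda_2,F_2)$ are active.

Suppose now that $(R_{n+1},F_n)$ and $(\Lambda_n,F_n)$ are active for some $n\geq2$. By (5.3), the pair $(R_{n+2}\cup\Lambda_{n+1},F_{n+1})$ is active. The set $\partial\Lambda_n\setminus F_n$ is counted. It contains $\Lambda_{n+1}$, because $(n+1)e+e'$ has exactly one neighbour in $\Lambda_n$. It does not meet $R_{n+2}$. Lemma 5.2(b) therefore shows that $(R_{n+2},F_{n+1})$ and $(\Lambda_{n+1},F_{n+1})$ are active, which completes the induction.

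Finally, each site $3e+e'+e''$ has two neighbours in $\Lambda_3$. Hence $\partial\Lambda_3\setminus F_3=\Lambda_2\cup\Lambda_4\cup Q$, and so $Q$ is counted. ∎

### 5.3 Separating the neighbours of the origin

**Lemma 5.5.** *For every unit vector $e$ we have $c_e\in\mathfrak B$.*

*Proof.* It suffices to show that $\{e\}$ is counted. Indeed, Lemma 5.2(b) applied to $(R_1,\{0\})$ then gives $\varepsilon_ec_e^*\in\mathfrak B$, where the sign $\varepsilon_e$ is a function of $n_0$ and so belongs to $\mathfrak B$.

*The case $d=1$.* By Lemmas 5.1 and 5.4, $\mathfrak B$ contains $T(R_n,R_{n+1})$ for all $n\geq1$. Iterated commutators of these operators give, up to sign,

$$B_n=D_{n,1}+D_{n,-1}\in\mathfrak B,\qquad D_{n,e}=c_e^*\,s_{2e}\cdots s_{(n-1)e}\,c_{ne}\qquad(n\geq3).$$

This sequence is tame, since only terms of $H$ which involve $e$ or $ne$ fail to commute with $D_{n,e}$. Moreover,

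$$D_{n,e}=\tfrac12\big(B_n-s_{ne}B_ns_{ne}\big),\qquad n_e=[D_{n,e},D_{n,e}^*]+\tfrac12(1+s_{ne}).$$

Lemma 5.3 gives $n_e\in\mathfrak B$.

*The case $d\ge2$.* Consider the tree with vertices $2,3,4,\dots$ and one more vertex $q$. Its edges are $\{n,n+1\}$ for $n\geq2$, and $\{3,q\}$. Each ordered pair $(e,e')$ defines a copy of this tree in $\mathbb Z^d$, by

$$n\mapsto ne+e',\qquad q\mapsto3e+2e'.$$

Different copies are disjoint. For a local operator $X$ on the tree, let $\Sigma(X)$ be the sum of its copies. Then $\Sigma$ preserves commutators and adjoints. Hence

$$\mathfrak g=\{X:\ \Sigma(X)\in\mathfrak B\}$$

is a Lie algebra closed under adjoints.

We have $\Sigma(c_n^*c_{n+1})=T(\Lambda_n,\Lambda_{n+1})$ and $\Sigma(c_3^*c_q)=T(\Lambda_3,Q)$. By Lemmas 5.1 and 5.4, $\mathfrak g$ contains the hopping operators along all edges of the tree. For distinct $i,j\in\{2,4,q\}$ it then contains $[c_i^*c_3,c_3^*c_j]=-s_3c_i^*c_j$, and consequently also

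$$[s_3c_2^*c_4,\ s_3c_4^*c_q]=-s_4c_2^*c_q .$$

The factor $s_4$ can now be moved along the tree. With $k_n=c_n^*c_{n+1}+c_{n+1}^*c_n$, one has $[k_n,[k_n,s_n]]=2(s_n-s_{n+1})$. For $n\geq4$, $k_n$ commutes with $c_2^*c_q$. By induction, $s_nc_2^*c_q\in\mathfrak g$ for all $n\ge4$.

The operators $B_n=\Sigma(s_nc_2^*c_q)$ thus form a tame sequence in $\mathfrak B$. Fix $(e,e')$, and put

$$x=2e+e',\qquad x'=3e+2e',\qquad z_n=ne+e'.$$

Conjugation by $u_n=c_{z_n}+c^*_{z_n}$ changes the sign of exactly one term of $B_n$. Therefore

$$c_x^*c_{x'}=\tfrac12\,s_{z_n}\big(B_n-u_nB_nu_n\big).$$

By Lemma 5.3, $c_x^*c_{x'}\in\mathfrak B$. Its commutator with its adjoint is $n_x-n_{x'}$.

Take the commutator of $n_x-n_{x'}$ with the operator (5.1) belonging to $(\Lambda_2,F_2)$. The result is $\varepsilon_xc_x^*$, so $\{x\}$ is counted. The only neighbour of $x$ in $R_2$ is $2e$, and the only neighbour of $2e$ in $R_1$ is $e$. Two applications of Lemma 5.1(b) show that $\{e\}$ is counted. ∎

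### 5.4 End of the proof

Let $F=\{x:|x|_1\le n\}$. We show by induction on $n\geq1$ that $c_x\in\mathfrak B$ for all $x\in F$. The case $n=1$ is Lemma 5.5.

Assume the statement for $n$. Then $\mathfrak B$ contains every operator supported in $F$. For $|x|_1=n$, let $O(x)$ be the set of neighbours of $x$ outside $F$. The pair $(\{x\},F\setminus\{x\})$ is active, so $(O(x),F)$ is active by Lemma 5.2(c).

Let $|z|_1=n+1$. There are two cases.

- If $z$ has two nonzero coordinates, decrease the modulus of either one by one. This gives two sites $x,x'\in F$ with $O(x)\cap O(x')=\{z\}$.
- If $z=(n+1)e$, then $\{z\}$ is obtained from $O(ne)$ by removing sites covered by the first case.

In both cases Lemma 5.2(b) shows that $(\{z\},F)$ is active. So $\varepsilon_zc_z^*\in\mathfrak B$ with a sign $\varepsilon_z$ supported in $F$, and hence $c_z\in\mathfrak B$.

We conclude that $\mathfrak B=\mathfrak A_{\rm loc}$. Therefore $\mathcal D\subset\mathcal M_S\cap\mathcal M_S'=\mathcal Z$. This proves Theorem 3.2. ∎

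## References

[AD] D. Ampelogiannis, B. Doyon, *Almost everywhere ergodicity in quantum lattice models*, arXiv:2112.12730.

[Ar] H. Araki, *On the XY-model on two-sided infinite chain*, Publ. RIMS 20 (1984), 277.

[AW] H. Araki, E. J. Woods, *Representations of the canonical commutation relations describing a nonrelativistic infinite free Bose gas*, J. Math. Phys. 4 (1963), 637.

[BBBG] D. Burgarth, S. Bose, C. Bruder, V. Giovannetti, *Local controllability of quantum networks*, Phys. Rev. A 79 (2009), 060305.

[BC] D. J. Brod, A. M. Childs, *The computational power of matchgates and the XY interaction on arbitrary graphs*, Quantum Inf. Comput. 14 (2014), 901.

[BFS] V. Bach, J. Fröhlich, I. M. Sigal, *Return to equilibrium*, J. Math. Phys. 41 (2000), 3985.

[BM] D. D. Botvich, V. A. Malyshev, *Unitary equivalence of temperature dynamics for ideal and locally perturbed Fermi-gas*, Commun. Math. Phys. 91 (1983), 301.

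[BR] O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 1, 2*, 2nd ed., Springer.

[DG] J. Dereziński, C. Gérard, *Asymptotic completeness in quantum field theory. Massive Pauli–Fierz Hamiltonians*, Rev. Math. Phys. 11 (1999), 383.

[DJ] J. Dereziński, V. Jakšić, *Return to equilibrium for Pauli–Fierz systems*, Ann. Henri Poincaré 4 (2003), 739.

[DJP1] J. Dereziński, V. Jakšić, C.-A. Pillet, *Perturbation theory of W\*-dynamics, Liouvilleans and KMS-states*, Rev. Math. Phys. 15 (2003), 447.

[DJP2] J. Dereziński, V. Jakšić, C.-A. Pillet, *Miniatures on open quantum systems*, arXiv:2601.20373.

[DK] W. De Roeck, A. Kupiainen, *'Return to equilibrium' for weakly coupled quantum systems: a simple polymer expansion*, Commun. Math. Phys. 305 (2011), 797.

[DLS] F. J. Dyson, E. H. Lieb, B. Simon, *Phase transitions in quantum spin systems with isotropic and nonisotropic interactions*, J. Stat. Phys. 18 (1978), 335.

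[FM] J. Fröhlich, M. Merkli, *Another return of 'return to equilibrium'*, Commun. Math. Phys. 251 (2004), 235.

[Fr] A. Frigerio, *Stationary states of quantum dynamical semigroups*, Commun. Math. Phys. 63 (1978), 269.

[HK] R. Høegh-Krohn, *Asymptotic fields in some models of quantum field theory I*, J. Math. Phys. 9 (1968), 2075.

[JP] V. Jakšić, C.-A. Pillet, *On a model for quantum friction III. Ergodic properties of the spin-boson system*, Commun. Math. Phys. 178 (1996), 627.

[KMS] M. Könenberg, M. Merkli, H. Song, *Ergodicity of the spin-boson model for arbitrary coupling strength*, Commun. Math. Phys. 336 (2015), 261.

[M1] M. Merkli, *Positive commutators in non-equilibrium quantum statistical mechanics*, Commun. Math. Phys. 223 (2001), 327.

[M2] M. Merkli, *Stability of equilibria with a condensate*, arXiv:math-ph/0405007.

[Mø] J. S. Møller, *Fully coupled Pauli–Fierz systems at zero and positive temperature*, arXiv:1210.7500.

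[N] H. Narnhofer, *Time asymptotics for interacting systems*, arXiv:2010.15481.

[R] D. W. Robinson, *Return to equilibrium*, Commun. Math. Phys. 31 (1973), 171.
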